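\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Jac}{Jac}

\begin{document}

\title[Strong openness for Griffiths semi-positive metrics]
{Strong openness and coherence for Griffiths semi-positive singular metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the strong openness property for all Griffiths semi-positive singular
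metrics on holomorphic vector bundles, in $L^p$ for every $p>0$, together with a
sharp volume estimate at the critical exponent. We also prove Inayama's
conjecture that the associated multiplier submodule sheaves are coherent.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex manifold of dimension $n$. For a plurisubharmonic (psh)
function $u$, let $\cI(u)$ be the sheaf of holomorphic germs $F$ such that
$|F|^2e^{-u}$ is locally integrable. Guan and Zhou \cite{GZ} proved Demailly's
strong openness conjecture
$$\cI(u)=\bigcup_{\varepsilon>0}\cI((1+\varepsilon)u).$$
This is a theorem about semi-positive line bundles. We extend it to arbitrary rank.

Let $E\to X$ be a holomorphic vector bundle of rank $r$. A \emph{Griffiths
semi-positive metric} $h$ on $E$ is the dual of a family of seminorms
$|\cdot|_{h^*}$ on the fibres of $E^*$, almost all of them norms, such that
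$\log|\xi|_{h^*}$ is psh on the total space of $E^*$. For Hermitian seminorms
this is the usual notion of a Griffiths semi-positive singular Hermitian metric.
We allow non-Hermitian seminorms as well. For $0<p<\infty$ put
$$\cE^p(h)_x:=\{F\in\cO(E)_x:\ |F|_h^p\text{ is integrable near }x\},
\qquad \cE(h):=\cE^2(h).$$
Two basic problems have been raised for Griffiths semi-positive singular Hermitian metrics.

\medskip
\emph{\textbf{Strong openness question} (see \cite[Remark 1.5]{Liu}):
Does one have, locally,
$$\cE(h)=\bigcup_{\varepsilon>0}\cE(h(\det h)^{\varepsilon})\,?$$}

\emph{\textbf{Coherence conjecture} (Inayama \cite[Conjecture 1.1]{Ina2}):
The sheaf $\cE(h)$ is coherent.}
\medskip

Under the stronger hypothesis of Nakano semi-positivity, which provides $L^2$
estimates for $\bar\partial$, coherence is due to Inayama \cite{Ina1} and strong
openness to Liu, Xiao, Yang and Zhou \cite{LXYZ}. Under Griffiths
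semi-positivity, coherence was known when the unbounded locus of $\det h$ is
discrete \cite{Ina2}, when $\det h$ has analytic singularities (Zou), and when
the non-integrability locus of $(\det h)^2$ is discrete (Yang); see
\cite[Remark 4.6]{LZ}. For related work see \cite{Wu1,Wu2,Liu}.

We settle both problems without additional hypotheses. Below, $\lambda_n$ is the
Lebesgue measure on $\C^n$, $o$ is the origin, and $\Delta^n_\delta$ is the
polydisc of radius $\delta$, with $\Delta^n=\Delta^n_1$.

\begin{Theorem}\label{t:main}
Let $h$ be a Griffiths semi-positive metric on $\Delta^n\times\C^r$, let $F$ be
a holomorphic section, and let
$$c:=\sup\{p>0:\ |F|_h^p\text{ is integrable near }o\}.$$
If $c<+\infty$, then for every neighborhood $U\subset\Delta^n$ of $o$,
\begin{equation}\label{e:main}
\liminf_{R\to+\infty}R^{c}\,\lambda_n(\{z\in U:\ |F|_h(z)>R\})>0.
\end{equation}
In particular, if $\int_{\Delta^n}|F|_h^p\,d\lambda_n<+\infty$ for some $p>0$,
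then there are $q>p$ and $\delta\in(0,1)$ with
$\int_{\Delta^n_\delta}|F|_h^q\,d\lambda_n<+\infty$.
\end{Theorem}

\begin{Theorem}\label{t:sheaf}
Let $h$ be a Griffiths semi-positive metric on $E\to X$, and let $0<p<\infty$.
\begin{enumerate}
\item For every psh function $\chi$,
$$\cE^p(h)=\bigcup_{q>p}\cE^q(h)=\bigcup_{\varepsilon>0}\cE^p(he^{-\varepsilon\chi}).$$
\item If Griffiths semi-positive metrics $h_j$ decrease to $h$ almost
everywhere, then $\cE^p(h)=\bigcup_j\cE^p(h_j)$.
\item The sheaf $\cE^p(h)$ is coherent.
\end{enumerate}
\end{Theorem}

The choice $\chi=-\log\det h$ answers the question above. The theorem of
\cite{GZ} is the case $r=1$, $p=2$, $h=e^{-\chi}$ of (1). Estimate
\eqref{e:main} is the higher rank form of the volume estimates conjectured in
\cite{DK,JM14} and proved in \cite{GZ2}.

\begin{Remark}\label{r:sharp}\normalfont
The order $R^{-c}$ in \eqref{e:main} is attained by $F=1$, $h=|z_1|^{-2}$.
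Finite rank is necessary: for $h=\bigoplus_{j\ge1}|z|^{-2+2/j}$ and
$F=(2^{-j})_j$ on the disc, $|F|_h$ lies in $L^2$ but in no $L^q$ with $q>2$
near $o$. We shall see that $|F|_h$ is comparable to $e^{\psi-\varphi}$ with
$\varphi,\psi$ psh, but openness fails for general functions of this form, as
$\varphi=\log|z|$, $\psi=-\log(-\log|z|)$ shows.
\end{Remark}

Our strategy is the valuative one of Jonsson and Musta\c{t}\u{a}
\cite{JM12,JM14}, which builds on \cite{FJ,BFJ}. Their conjecture that jumping
numbers are computed by quasi-monomial valuations was proved by Xu \cite{Xu} in
its weak form for log canonical thresholds, and recently in full by Bao, Guan,
Mi, Sun, Yuan and Zhou \cite{BGMSYZ}. These results correspond to $\psi=0$ and to
$\psi=\log|g|$ with $g$ holomorphic. We need an arbitrary psh function $\psi$
(Proposition \ref{p:val}). We obtain this case from a uniform degree bound for
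minimizing valuations (Theorem \ref{t:degree}), which is proved by induction on
the dimension using resultants. Like the proof in \cite{BGMSYZ}, it ends with a
count of values, but it uses neither \cite{Xu} nor \cite{BGMSYZ}. The second
ingredient, Proposition \ref{p:dual}, shows that along a monomial valuation the
growth of $|F|_h$ is detected by one holomorphic section of $E^*$. The proof
does not give an explicit value of $q$.

\section{Results needed for the proofs}

Psh functions are assumed not to be identically $-\infty$. We use standard facts
on Lelong numbers, multiplier ideals and coherent sheaves from \cite{Dem,Dem2},
and on valued fields from \cite{EP}. The symbol $\asymp$ means comparability up
to positive constants.

\subsection{Psh functions attached to the metric}

Let $E=U\times\C^r$, where $U$ is a ball. Put
$$B_z:=\{\xi:|\xi|_{h^*(z)}<1\},\qquad \varphi(z):=-\tfrac12\log\lambda_r(B_z).$$
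Thus $\varphi(z)>-\infty$ exactly when $h^*(z)$ is a norm. If $h$ is Hermitian,
$e^{-2\varphi}$ is a constant multiple of $\det h$.

\begin{Lemma}\label{l:psi}
The function $\varphi$ is psh. There is a psh function $\Psi$ on $U\times\C^r$
with $\Psi(z,as)=\Psi(z,s)+\log|a|$ such that, wherever $\varphi(z)>-\infty$,
\begin{gather}
|s|_h\asymp e^{\Psi(z,s)-\varphi(z)},\label{e:dc}\\
\int_{\C^r}|\langle s,\xi\rangle|^2\exp(-e^{2\Psi(z,s)})\,d\lambda_r(s)
\asymp|\xi|_{h^*}^2e^{-2r\varphi},\label{e:gauss}\\
\int_{B_z}|\langle s,\xi\rangle|^2d\lambda_r(\xi)\asymp|s|_h^2e^{-2\varphi},\label{e:ball}
\end{gather}
with constants depending only on $r$. Moreover, locally in $U$,
\begin{equation}\label{e:euclid}
C^{-1}e^{\varphi}|\xi|\le|\xi|_{h^*}\le C|\xi|.
\end{equation}
\end{Lemma}

\begin{proof}
Berndtsson's theorem \cite[Theorem 1.1]{Ber1} says that the logarithm of the
fibrewise Bergman kernel (on the diagonal) of a pseudoconvex domain is psh or
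identically $-\infty$. At the centre of a balanced fibre, this kernel is the
reciprocal of the volume. Applied to $\{|\xi|_{h^*}<1\}$, the theorem shows that
$\varphi$ is psh.

For $s\neq0$, let $e^{-2\Psi(z,s)}$ be the volume of $B_z\cap s^\perp$, where
$s^\perp$ carries the fibre measure of $\lambda_r$ under
$\langle s,\cdot\rangle:\C^r\to\C$. On $\{s_1\ne0\}$, in the coordinates
$\xi_2,\dots,\xi_r$, this measure is $|s_1|^{-2}\lambda_{r-1}$, and similarly
for the other indices. Hence $\Psi$ is psh on $\{s\ne0\}$ by the same theorem.
By homogeneity it extends by $-\infty$ across $s=0$.

If $B_z$ is an ellipsoid, the two sides of each of
\eqref{e:dc}--\eqref{e:ball} are proportional, by a linear change of variables.
The general case follows from John's theorem: every norm on $\C^r$ is comparable
to a Hermitian norm, with constants depending only on $r$. The upper bound in
\eqref{e:euclid} follows from upper semicontinuity. It implies the lower bound,
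because the product of the singular values of the comparable Hermitian norm is
$\asymp e^{\varphi}$.
\end{proof}

The construction is pointwise, so it commutes with holomorphic pull-backs under
which $\varphi$ does not become identically $-\infty$. The next lemma is known
for Hermitian metrics (cf. \cite{Ina1,LLYZ}).

\begin{Lemma}\label{l:twist}
For psh $\chi$, the sheaf of holomorphic sections $s$ such that
$|s|_h^2e^{-2\varphi-2\chi}$ is locally integrable is coherent.
\end{Lemma}

\begin{proof}
In polar coordinates, the integral in \eqref{e:ball} is a constant times the
integral of $|\langle s,\xi\rangle|^2|\xi|_{h^*}^{-2r-2}$ over the unit sphere.
So the sheaf is the direct image of
$\cO(1)\otimes\cI((2r+2)\log|\xi|_{h^*}+2\chi)$ under
$U\times\mathbb{P}^{r-1}\to U$. Apply the coherence theorems of Nadel and Grauert.
\end{proof}

\subsection{Arnold multiplicities and Demailly's approximation}

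For a measurable function $G$ put
$$\sigma_x(G):=\inf\{\sigma>0:\ e^{2G/\sigma}\text{ is integrable near }x\}.$$
This quantity is monotone and positively homogeneous in $G$, and it commutes
with finite maxima. By H\"older's inequality it is subadditive. By Skoda's
theorem, $\sigma_x(-u)$ is finite for psh $u$, and it vanishes if the Lelong
number of $u$ at $x$ does.

Let $u$ be psh near a closed ball, and let $g_1,\dots,g_l$ generate $\cI(2mu)$
there. Put $u_m:=\frac1{2m}\log\sum|g_j|^2$. Demailly's approximation theorem
and the definition of $\cI$ give, locally,
\begin{equation}\label{e:dem}
u\le u_m+O(1),\qquad e^{2m(u_m-u)}\in L^1_{\rm loc}.
\end{equation}
For any psh $\varphi,\psi$, the functions $G=\psi-\varphi$ and
$G_m=\psi_m-\varphi_m$ therefore satisfy $\sigma_x(\pm(G-G_m))\le1/m$. Hence
\begin{equation}\label{e:close}
|\sigma_x(G)-\sigma_x(G_m)|\le 1/m.
\end{equation}
Let $\mu:Y\to U$ be a log resolution of $\cI(2m\varphi)$ and $\cI(2m\psi)$, with
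simple normal crossing divisor $\sum D_i$, and let $A(D_i):=1+\ord_{D_i}\Jac\mu$.
A change of variables gives
\begin{equation}\label{e:res}
\sigma_x(G_m)=\max\bigl(\{0\}\cup\{\kappa_i:x\in\mu(D_i)\}\bigr),\qquad
\kappa_i:=\frac{\ord_{D_i}\varphi_m-\ord_{D_i}\psi_m}{A(D_i)}.
\end{equation}

\subsection{$L^2$ extension and a section of the dual bundle}

Fix $t\in\R_{>0}^k$. For $\tau\ge0$ let
$$P_\tau:=\{y\in\C^k:|y_i|\le e^{-t_i\tau}\ \forall i\},\qquad
\Sigma_\tau:=\{y\in P_\tau:|y_i|\ge\tfrac12e^{-t_i\tau}\ \forall i\}.$$
If $u$ is psh near $P_0$, then $\max_{P_\tau}u$ is convex in $\tau$. The Kiselman
number $\nu(u):=-\lim\tau^{-1}\max_{P_\tau}u$ is finite, and
\begin{equation}\label{e:upper}
u\le-\nu(u)\tau+O(1)\quad\text{on }P_\tau.
\end{equation}
Recall that $\nu$ is additive, since it can also be computed from means over
tori, and that $\nu(\max(u,u'))=\min(\nu(u),\nu(u'))$. For a holomorphic function
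$f=\sum c_\alpha y^\alpha\not\equiv0$ one has
$\nu(\log|f|)=\min\{\langle\alpha,t\rangle:c_\alpha\ne0\}$. If the $t_i$ are
linearly independent over $\Q$, a single monomial dominates, so
\begin{equation}\label{e:lower}
\log|f|\ge-\nu(\log|f|)\tau-O(1)\quad\text{on }\Sigma_\tau\text{ for large }\tau.
\end{equation}

We use the Ohsawa--Takegoshi theorem in the following form.

\begin{Theorem}[\cite{OT}]\label{t:OT}
Let $\Omega\subset\C^N$ be pseudoconvex, let $u$ be psh on $\Omega$, and let
$H=\Omega\cap\{w_1=0\}$. Every holomorphic $f$ on $H$ with
$\int_H|f|^2e^{-u}<\infty$ has a holomorphic extension $\tilde f$ to $\Omega$ with
$$\int_\Omega\frac{|\tilde f|^2e^{-u}}{(1+|w_1|^2)^2}\,d\lambda_N
\le C_0\int_H|f|^2e^{-u}d\lambda_{N-1},$$
where $C_0$ is an absolute constant.
\end{Theorem}

The next lemma concerns a filtration by growth exponents, in the spirit of \cite{Ber2}.

\begin{Lemma}\label{l:norms}
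Let $\|\cdot\|_\tau$, $\tau\ge0$, be norms on a complex vector space $V$ of
dimension $d<\infty$. Assume that for each $\eta\ne0$ the function
$\log\|\eta\|_\tau$ is convex in $\tau$, with finite slope $-\ell(\eta)$ at
infinity. Then $V$ has a basis $e_1,\dots,e_d$ such that, uniformly in $\eta=\sum a_ie_i$,
$$|a_j|\le e^{\ell(e_j)\tau+o(\tau)}\|\eta\|_\tau\qquad(1\le j\le d).$$
\end{Lemma}

\begin{proof}
The sets $\{\ell\ge a\}\cup\{0\}$ are subspaces. Choose a basis adapted to this
filtration, ordered so that the numbers $\ell_j=\ell(e_j)$ are nonincreasing.
On the unit sphere of ${\rm span}(e_j,\dots,e_d)$, the continuous functions
$\tau^{-1}\log(\|\eta\|_\tau/\|\eta\|_0)$ increase to $-\ell(\eta)\ge-\ell_j$.
By compactness, $\|\eta\|_\tau\ge e^{-\ell_j\tau-o(\tau)}\|\eta\|_0$ uniformly
on this span.

Replace $\|\cdot\|_\tau$ by uniformly comparable Hermitian norms. By the min-max
principle, the $j$-th smallest eigenvalue of the Gram matrix of $(e_i)$ is at
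least $e^{-2\ell_j\tau-o(\tau)}$. Thus
$\|e_1\wedge\dots\wedge e_d\|_\tau\ge e^{-\tau\sum\ell_i-o(\tau)}$. The lemma
follows from Hadamard's inequality
$|a_j|\,\|e_1\wedge\dots\wedge e_d\|_\tau\le\|\eta\|_\tau\prod_{i\ne j}\|e_i\|_\tau$.
\end{proof}

\begin{Proposition}\label{p:dual}
Let $h$ be a Griffiths semi-positive metric on the trivial bundle near $P_0$,
and let $F\not\equiv0$ be a holomorphic section. With $\varphi,\Psi$ as in Lemma
\ref{l:psi}, put $\psi=\Psi(\cdot,F)$ and $\kappa=\nu(\varphi)-\nu(\psi)$. Then
there is a polynomial section $\xi$ of the dual bundle with
$\langle F,\xi\rangle\not\equiv0$ and
$$\nu(\log|\xi|_{h^*})-\nu(\log|\langle F,\xi\rangle|)\ge\kappa.$$
If the $t_i$ are linearly independent over $\Q$, there is consequently $c_0>0$
such that $|F|_h\ge c_0e^{\kappa\tau}$ on $\Sigma_\tau$ for large $\tau$.
\end{Proposition}

\begin{proof}
Let $y^\tau$ be a point of the distinguished boundary of $P_\tau$ at which
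$\varphi+\psi$ attains its maximum over $P_\tau$. By \eqref{e:upper} and the
additivity of $\nu$,
$$\varphi(y^\tau)=-\nu(\varphi)\tau+o(\tau),\qquad
\psi(y^\tau)=-\nu(\psi)\tau+o(\tau).$$
By \eqref{e:dc} there is a vector $\xi_0$, depending on $\tau$, with
$|\xi_0|_{h^*(y^\tau)}=1$ and
$$\langle F(y^\tau),\xi_0\rangle=|F|_h(y^\tau)=e^{\kappa\tau+o(\tau)}.$$

Put $w_i=y_i/y_i^\tau-1$. Extend $s\mapsto\langle s,\xi_0\rangle$ from
$\{y^\tau\}\times\C^r$ to $\Delta^k\times\C^r$ by applying Theorem \ref{t:OT}
$k$ times. At the $j$-th step use the coordinate $w_j$ and the psh weight
$e^{2\Psi}+2\sum_{i<j}\log(1+|w_i|^2)$. The weights are invariant under
$s\mapsto e^{i\theta}s$, so keeping only the part of degree one in $s$ does not
increase the integral. By \eqref{e:gauss} we obtain a holomorphic section
$\xi^\tau$ on $\Delta^k$ with $\xi^\tau(y^\tau)=\xi_0$ and
\begin{equation}\label{e:ext}
\int_{y\in\Delta^k}\frac{|\xi^\tau|^2_{h^*}e^{-2r\varphi}}{\prod_i(1+|w_i|^2)^2}\,d\lambda_k(w)
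\le Ce^{-2r\varphi(y^\tau)},
\end{equation}
where $C$ does not depend on $\tau$.

For large $\tau$, on $2P_\tau$ we have $|w_i|\le3$ and
$\varphi\le-\nu(\varphi)\tau+O(1)$. The submean inequality for the psh function
$|\xi^\tau|^2_{h^*}$ then gives $\max_{P_\tau}|\xi^\tau|_{h^*}\le e^{o(\tau)}$.

On all of $\Delta^k$ we have $|w_i|\le2e^{t_i\tau}$, and
$|\xi^\tau|\le C|\xi^\tau|_{h^*}e^{-r\varphi}$ by \eqref{e:euclid}. So
\eqref{e:ext} also gives $|\xi^\tau|\le e^{B\tau}$ on $\Delta^k_{1/2}$ for some
constant $B$ and all large $\tau$. Fix an integer $N$ with
$B-N\min t_i<\min(0,\kappa)$, and let $\eta^\tau$ be the Taylor polynomial of
$\xi^\tau$ at $0$ of degree $N$. By Cauchy's estimates,
$|\xi^\tau-\eta^\tau|=O(e^{(B-N\min t_i)\tau})$ on $P_\tau$. Hence
$$\max_{P_\tau}|\eta^\tau|_{h^*}\le e^{o(\tau)},\qquad
|\langle F,\eta^\tau\rangle(y^\tau)|=e^{\kappa\tau+o(\tau)}.$$

Apply Lemma \ref{l:norms} to the space of polynomial sections of degree at most
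$N$, with $\|\eta\|_\tau=\max_{P_\tau}|\eta|_{h^*}$. Here
$\ell(\eta)=\nu(\log|\eta|_{h^*})$. Expanding $\eta^\tau$ in the resulting basis gives
$$e^{\kappa\tau}\le e^{o(\tau)}\sum_je^{\ell(e_j)\tau}\max_{P_\tau}|\langle F,e_j\rangle|.$$
Letting $\tau\to\infty$, we see that $\xi=e_j$ has the required property for some $j$.

The last assertion follows from $|F|_h\ge|\langle F,\xi\rangle|/|\xi|_{h^*}$,
\eqref{e:upper} and \eqref{e:lower}.
\end{proof}

\subsection{Abhyankar valuations}

Let $K_n=\C(z_1,\dots,z_n)$. Valuations are trivial on $\C$ and, unless stated
otherwise, real valued. The trivial valuation is allowed. We call a
transcendence basis $g=(g_1,\dots,g_n)$ of $K_n/\C$ a \emph{$v$-basis} if
$$v\Bigl(\sum c_\alpha g^\alpha\Bigr)=\min\Bigl\{\sum_i\alpha_iv(g_i):c_\alpha\ne0\Bigr\}$$
for every nonzero complex polynomial. The same definition applies to any
finitely generated field over $\C$.

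A $v$-basis exists exactly when $v$ is an \emph{Abhyankar valuation}, that is,
when the rational rank of $v$ and the transcendence degree of its residue field
add up to the transcendence degree of the field. By Abhyankar's inequality for
field extensions, the restriction of an Abhyankar valuation to a subfield
containing $\C$ is Abhyankar. Let $\cA_n$ be the set of Abhyankar valuations of $K_n$.

\begin{Theorem}[{\cite[Proposition 2.8]{ELS}, \cite[\S3]{JM12}}]\label{t:ELS}
Let $v\in\cA_n$ be nontrivial. There are a birational morphism
$\pi:Y\to\mathbb P^n$ with $Y$ smooth, an irreducible subvariety $W\subset Y$ of
codimension $k\geq1$, and positive numbers $t_1,\dots,t_k$ linearly independent
over $\Q$, with the following property. Near a general point of $W$ there are
algebraic local coordinates $y=(y',y'')\in\C^k\times\C^{n-k}$ such that
$W=\{y'=0\}$ and
\begin{equation}\label{e:mono}
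v(f)=\min\{\langle\alpha,t\rangle:c_\alpha\not\equiv0\}
\end{equation}
for each regular function $f=\sum c_\alpha(y'')(y')^\alpha$.
\end{Theorem}

The \emph{log discrepancy} is $A(v):=t_1+\dots+t_k+v(J)$, where
$J=\det(\partial z/\partial y)$. For trivial $v$ put $A(v)=0$. The following
standard lemma shows in particular that $A(v)$ does not depend on the choices.

\begin{Lemma}\label{l:jac}
For $v\in\cA_n$ and $f_1,\dots,f_n\in K_n^*$, with
$\Jac f=\det(\partial f_i/\partial z_j)$,
$$\sum_iv(f_i)-v(\Jac f)\le A(v).$$
Equality holds if $f$ is a $v$-basis. In particular $A(v)\ge\sum v(z_i)$. If all
$v(z_i)\ge0$, then $0\le v(g)\le A(v)\deg g$ for every nonzero polynomial $g$.
\end{Lemma}

\begin{proof}
We may assume $v$ nontrivial. Let $\partial_j=y_j\partial/\partial y_j$ for
$j\le k$, and $\partial_j=\partial/\partial y_j$ for $j>k$. Each $g\in K_n^*$ has
a unique leading term $\hat g=c\,(y')^\alpha$, with $c\in\C(W)^*$ and
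$\alpha\in\Z^k$. Moreover $v(\partial_jg/g)\ge0$, and the residue of
$\partial_jg/g$ is $\partial_j\hat g/\hat g$. The inequality follows from
$$\det(\partial_jf_i/f_i)=\frac{y_1\cdots y_k\,J\,\Jac f}{f_1\cdots f_n}.$$
If $f$ is a $v$-basis, the $\hat f_i$ are algebraically independent. The Jacobian
criterion then shows that the determinant has nonzero residue, which gives equality.

For the last statement, apply the inequality to $g$ and the $z_j$ with $j\ne i$.
This gives $v(g)\le v(\partial g/\partial z_i)+A(v)$. Now use induction on $\deg g$.
\end{proof}

We say that $v$ is \emph{centred at $o$} if all $v(z_i)>0$. Then $A(v)>0$ and
$\pi(W)=\{o\}$. Formula \eqref{e:mono} extends $v$ to holomorphic germs at $o$.
The value of a germ is the limit of the values of its Taylor polynomials, so it
does not depend on the chart. For a function $u$ near $o$, write
$u^b(y')=u(\pi(y',b))$, where $b$ ranges over a small polydisc in $\C^{n-k}$
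(a point if $k=n$). After rescaling $y'$, these functions are defined near $P_0$.
By \eqref{e:lower}, for almost every $b$ there is $c_b>0$ with
\begin{equation}\label{e:vol}
\int_{\Sigma_\tau}|J(y',b)|^2d\lambda_k(y')\ge c_be^{-2A(v)\tau}
\quad\text{for large }\tau.
\end{equation}
The next lemma is a variant of results in \cite{BFJ,JM14}.

\begin{Lemma}\label{l:value}
Let $v\in\cA_n$ be centred at $o$, and let $u,\varphi,\psi$ be psh near $o$.
Then $\nu(u^b)$ equals a constant $v(u)$ for almost every $b$, and
\begin{gather}
v(u_m)\le v(u)\le v(u_m)+A(v)/m,\label{e:vapprox}\\
v(\varphi)-v(\psi)\le\sigma_o(\psi-\varphi)A(v).\label{e:vineq}
\end{gather}
\end{Lemma}

\begin{proof}
For $u_m$ the first assertion is clear, with $v(u_m)=\frac1m\min_jv(g_j)$.
Suppose that $e^{2(\psi_m-\varphi)/\sigma}$ is integrable near $o$. By Fubini's
theorem, for almost every $b$ the integral of
$e^{2(\psi_m^b-\varphi^b)/\sigma}|J(\cdot,b)|^2$ over $\Sigma_\tau$ stays bounded
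as $\tau\to\infty$. By \eqref{e:upper}, \eqref{e:lower} and \eqref{e:vol},
$$\nu(\varphi^b)-v(\psi_m)\le\sigma A(v).$$
Take $\varphi=\psi=u$ and $\sigma=1/m$. Together with \eqref{e:dem}, this gives
$v(u_m)\le\nu(u^b)\le v(u_m)+A(v)/m$ for all $m$ and almost every $b$. So
$\nu(u^b)=\lim v(u_m)$, and \eqref{e:vapprox} holds. For \eqref{e:vineq}, take
$\sigma=\sigma_o(\psi-\varphi)+2/m$ and let $m\to\infty$.
\end{proof}

\begin{Lemma}\label{l:limit}
Let $v_m\in\cA_n$ satisfy $v_m(z_i)\ge0$ and $A(v_m)\le1$. Assume that each $v_m$
has a $v_m$-basis consisting of polynomials of degree at most $N$, with $N$
independent of $m$. Let $\omega$ be a nonprincipal ultrafilter on $\mathbb N$.
Then the pointwise limit $v=\lim_\omega v_m$ belongs to $\cA_n$, and $A(v)\le1$.
\end{Lemma}

\begin{proof}
Let $\mathbf k=\C^{\mathbb N}/\omega$ be the ultrapower of $\C$. A nonzero
$f\in\mathbf k[z]$ is represented by nonzero complex polynomials $f_m$ of bounded
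degree. By Lemma \ref{l:jac}, $v^*(f):=\lim_\omega v_m(f_m)$ is finite. This
defines a valuation of $\mathbf k(z)$ which is trivial on $\mathbf k$ and extends $v$.

The given bases define $g_1,\dots,g_n\in\mathbf k[z]$. Passing to the limit in
their defining property, we get
$v^*(\sum c_\alpha g^\alpha)=\min\{v^*(g^\alpha):c_\alpha\ne0\}$ for finite sums
with $c_\alpha\in\mathbf k$. Let $L\subset\mathbf k$ be generated over $\C$ by
the coefficients of the $g_i$. A transcendence basis of $L/\C$, together with the
$g_i$, is a $v^*$-basis of $L(z)$ over $\C$. Thus $v^*$ is Abhyankar on $L(z)$,
and so is its restriction $v$.

Finally, if $f$ is a $v$-basis, Lemma \ref{l:jac} gives
$A(v)=\lim_\omega(\sum v_m(f_i)-v_m(\Jac f))\le1$.
\end{proof}

\subsection{A degree bound for minimizing valuations}

Let $C\ge1$. We call $v\in\cA_n$ \emph{$C$-minimal} if it minimizes $A+\Theta$ on
$\cA_n$ for some function of the form
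\begin{equation}\label{e:theta}
\Theta(w)=\frac1m\Bigl(w(q)-\min_{1\le j\le l}\bigl(w(f_j)+a_j\bigr)\Bigr).
\end{equation}
Here $m>0$ and the $a_j$ are real numbers, and $q,f_1,\dots,f_l$ are nonzero
polynomials of degree at most $Cm$.

\begin{Theorem}\label{t:degree}
There is $N=N(n,C)$ such that every $C$-minimal $v\in\cA_n$ has a $v$-basis
consisting of polynomials of degree at most $N$.
\end{Theorem}

The point is that $N$ does not depend on $m$. Allowing $q$ to have large degree
makes minimality stable under projection, and this drives the induction.

Write $x=(z_1,\dots,z_{n-1})$, $\zeta=z_n$ and $K=\C(x)$, and let $\bar K$ be an
algebraic closure of $K$. For a valuation $\bar u$ of $\bar K$, $\beta\in\bar K$
and $\rho\in\R$, let $[\bar u,\beta,\rho]$ be the restriction to $K_n$ of the
Gauss valuation
\begin{equation}\label{e:disc}
\sum_ic_i(\zeta-\beta)^i\longmapsto\min_i(\bar u(c_i)+i\rho).
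\end{equation}
The centre $\beta$ may be replaced by any point of the disc
$\D=\{\beta'\in\bar K:\bar u(\beta'-\beta)\ge\rho\}$. For a nonzero polynomial
$g$, let $d(g)$ be the largest index attaining the minimum in \eqref{e:disc}.
It is additive under products, and it equals the number of roots of $g$ in $\D$.
Roots are always taken in the variable $\zeta$ and counted with multiplicity.

\begin{Lemma}\label{l:disc}
{\rm(a)} Every $v\in\cA_n$ has the form $[\bar u,\beta,\rho]$ with
$\bar u|_K\in\cA_{n-1}$.

{\rm(b)} Let $w=[\bar u,\beta,\rho]$ with $u=\bar u|_K\in\cA_{n-1}$. Then
$w\in\cA_n$ and $A(w)=A(u)+\rho$. If $0\ne g\in K[\zeta]$ has a root in $\D$,
then any $u$-basis together with $g$ is a $w$-basis.
\end{Lemma}

\begin{proof}
(a) Extend $v$ to $\bar K(\zeta)$, and let $\bar u$ be its restriction to $\bar K$.
Suppose that $\beta\mapsto v(\zeta-\beta)$ has no maximum. For each $\beta$ choose
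$\beta'$ with a larger value. Then $(\zeta-\beta)/(\beta'-\beta)$ has residue $1$.
So $\bar K(\zeta)$ and $\bar K$ have the same value group and residue field,
contradicting $v\in\cA_n$. Thus a maximum $\rho$ is attained at some $\beta$, and
$v$ agrees with \eqref{e:disc} on all linear polynomials, hence everywhere.

(b) Such a $g$ exists, for instance the minimal polynomial of $\beta$. For
$c_j\in K^*$ the numbers $d(c_jg^j)=jd(g)$ are distinct, so
$w(\sum c_jg^j)=\min w(c_jg^j)$. This proves the assertion about bases. Since
$d(g)\ge1$ and $\bar u$ is trivial on $\Q$, we have
$w(\partial g/\partial\zeta)=w(g)-\rho$. The equality case of Lemma \ref{l:jac}
now gives $A(w)=A(u)+\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:degree}]
Write $v=[\bar u,\beta,\rho]$, with disc $\D$, and put $u=v|_K$. If $n=1$, then
$\zeta-\beta$ is a $v$-basis. Let $n\ge2$ and assume the theorem for $n-1$.

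\smallskip
\emph{1) One of the $f_j$ has at least $m$ roots in $\D$.}
Let $v_\varepsilon=[\bar u,\beta,\rho-\varepsilon]$. For small $\varepsilon>0$,
$$A(v_\varepsilon)=A(v)-\varepsilon,\qquad v_\varepsilon(q)\le v(q),\qquad
v_\varepsilon(f_j)=v(f_j)-\varepsilon d(f_j).$$
Minimality gives $0\le-\varepsilon+\frac\varepsilon m\max_jd(f_j)$. So some
$f=f_j$ has $d(f)\ge m$.

Let $\beta_1,\dots,\beta_e$ be all the roots of $f$, where $e\le Cm$, and let
$f_*\in\C[x]$ be its leading coefficient in $\zeta$. If $H$ has degree at most
$M$ in $\zeta$, the resultant
\begin{equation}\label{e:resultant}
f_*^M\prod_{i=1}^eH(\beta_i)
\end{equation}
is a polynomial of degree $M$ in the coefficients of $f$ and of degree $e$ in
those of $H$.

\smallskip
\emph{2) The valuation $u$ is $2C^2$-minimal.}
Introduce variables $S$ and $T=(T_0,\dots,T_l)$, and put
$$P(\zeta)=\sum_{j=1}^lT_jf_j(x,\zeta+T_0),\qquad Q(\zeta)=q(x,\zeta+T_0).$$
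Note that $P(\beta_i)\ne0$ and $Q(\beta_i)\ne0$. For $H=P+SQ$ and
$M=\lfloor Cm\rfloor$, write \eqref{e:resultant} as $\sum_kR_k(x,T)S^k$. The
polynomials $R_k$ have degree at most $2C^2m^2$ in $x$. The quotient $R_k/R_0$
is the $k$-th elementary symmetric function of the $Q(\beta_i)/P(\beta_i)$.

Let $u'\in\cA_{n-1}$. Choose an extension $\bar u'$ to $\bar K$, taking
$\bar u'=\bar u$ if $u'=u$. Extend it to $\bar K(T)$ as the Gauss valuation with
weights $\rho,a_1,\dots,a_l$. For $w_i=[\bar u',\beta_i,\rho]$, minimality of $v$
and Lemma \ref{l:disc} give
\begin{equation}\label{e:each}
\frac1m\,\bar u'\Bigl(\frac{Q(\beta_i)}{P(\beta_i)}\Bigr)=\Theta(w_i)
\ge\Theta(v)+A(u)-A(u').
\end{equation}
Hence, for $1\le k\le e$,
\begin{equation}\label{e:sym}
A(u')+\frac{\bar u'(R_k)-\bar u'(R_0)}{km}\ge A(u)+\Theta(v).
\end{equation}
Let $k$ be the number of indices for which \eqref{e:each} is an equality when
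$u'=u$. These include all $i$ with $\beta_i\in\D$, because then $w_i=v$. So
$k\ge m$. For this $k$ and $u'=u$, the symmetric function has exactly one term of
least value. Thus \eqref{e:sym} is an equality at $u'=u$.

Choose a term $q'(x)T^\alpha$ of $R_k$ whose value is $\bar u(R_k)$. Replacing
$\bar u'(R_k)$ by its upper bound $u'(q')+\bar u'(T^\alpha)$ preserves both
\eqref{e:sym} and the equality at $u$. The number $\bar u'(T^\alpha)$ does not
depend on $u'$. Also $\bar u'(R_0)=\min_j(u'(f_j')+a_j')$, where the
$f_j'\in\C[x]$ are the nonzero coefficients of $R_0$ and the $a_j'$ do not depend
on $u'$. So $u$ minimizes $A+\Theta'$, where $\Theta'$ has the form
\eqref{e:theta} with $km$ in place of $m$. The degrees are at most
$2C^2m^2\le2C^2km$, as required.

By induction there is a $u$-basis $g=(g_1,\dots,g_{n-1})$ of polynomials of degree
at most $N'=N(n-1,2C^2)$. By Lemma \ref{l:disc}(b), it remains to find a nonzero
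polynomial of bounded degree with a root in $\D$.

\smallskip
\emph{3) A refinement of $\bar u$ with values in $\Q^{n-1}$.}
Order $\Q^{n-1}$ by $\Lambda(\alpha)=\sum\alpha_iu(g_i)$, breaking ties
lexicographically. Then $\gamma(\sum c_\alpha g^\alpha)=\min\{\alpha:c_\alpha\ne0\}$
is a valuation of $\C(g)$ with group $\Z^{n-1}$ and residue field $\C$. Extend it
to the algebraic extension $\bar K$. The extension has values in $\Q^{n-1}$ and
residue field $\C$. Both $\Lambda\circ\gamma$ and $\bar u$ extend $u|_{\C(g)}$, so
they are conjugate over $\C(g)$. After conjugating $\gamma$, we may assume
$\bar u=\Lambda\circ\gamma$.

Put $a=(2nN')^{n-1}$. We claim that for $0\ne\phi\in\C[x]$,
\begin{equation}\label{e:height}
\gamma(\phi)\in\tfrac1{a!}\Z^{n-1},\qquad\|\gamma(\phi)\|_\infty\le a\deg\phi.
\end{equation}
We may assume $\delta=\deg\phi\ge1$. Consider the products $g^\alpha\phi^j$ with
$0\le\alpha_i\le a\delta$ and $0\le j\le a$. There are more than
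$a^n\delta^{n-1}$ of them. They have degree at most $nN'a\delta$, so they lie in
a space of dimension at most $(2nN'a\delta)^{n-1}=a^n\delta^{n-1}$. Hence they
satisfy a linear relation, in which two terms must have the same value:
$\alpha+j\gamma(\phi)=\alpha'+j'\gamma(\phi)$. Necessarily $j\ne j'$, and
\eqref{e:height} follows.

Let $\beta_0$ be the arithmetic mean of the roots of $f$ in $\D$. Then
$\beta_0\in\D$. The decomposition group $\Gamma\subset{\rm Gal}(\bar K/K)$ of
$\gamma$ preserves $\bar u$. The translates of $\D$ under $\Gamma$ are equal or
disjoint, and each contains at least $m$ roots of $f$. So there are at most $C$
of them. The stabilizer of $\D$ fixes $\beta_0$. Thus $\beta_0$ has degree at
most $C$ over the fixed field of $\Gamma$. This field is the henselization of
$(K,\gamma)$ and has the same value group as $K$. Since the ramification index is
at most the degree,
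\begin{equation}\label{e:lattice}
\gamma(K(\beta_0)^*)\subset\tfrac1{a'}\Z^{n-1},\qquad a':=a!\,\lfloor C\rfloor!.
\end{equation}

\smallskip
\emph{4) Counting values.}
Let $V_N\subset\C[x,\zeta]$ be the space of polynomials of degree at most $N$.
Suppose that no nonzero $\phi\in V_N$ has a root in $\D$. Then
$\phi\mapsto\phi(\beta_0)$ is injective on $V_N$. Since $\gamma$ has residue
field $\C$, the expression $\gamma(\phi(\beta_0))$ takes exactly $\binom{N+n}n$
values on $V_N\setminus\{0\}$.

Fix $0\neq\phi\in V_N$. If $\beta_i\in\D$, factoring $\phi$ gives
$\bar u(\phi(\beta_i)/\phi(\beta_0)-1)>0$, and hence
$\gamma(\phi(\beta_i))=\gamma(\phi(\beta_0))$. Among the $e$ values
$\gamma(\phi(\beta_i))$, let $k_1$ be smaller than $\gamma(\phi(\beta_0))$ and
$k_2$ equal to it. Then $k_2\ge m$.

Form \eqref{e:resultant} with $H=S-\phi$ and $M=N$. Its coefficients are
polynomials in $x$ of degree at most $2CmN$. The elementary symmetric functions
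of the $\phi(\beta_i)$ of orders $k_1$ and $k_1+k_2$ each have a unique term of
least value. So the coefficients of $S^{e-k_1}$ and $S^{e-k_1-k_2}$ are nonzero,
and their values differ by $k_2\gamma(\phi(\beta_0))$. By \eqref{e:height},
$$\|\gamma(\phi(\beta_0))\|_\infty\le\frac{4aCmN}{k_2}\le4aCN.$$
Together with \eqref{e:lattice}, this yields
$$\binom{N+n}n\le(8aa'CN+1)^{n-1}.$$
This fails once $N$ is large in terms of $n$ and $C$, which completes the induction.
\end{proof}

\subsection{Valuations computing the multiplicity of a difference}

\begin{Proposition}\label{p:val}
Let $\varphi,\psi$ be any psh functions near $o\in\C^n$, and let
$\sigma=\sigma_o(\psi-\varphi)$. Assume that for some $M>0$,
\begin{equation}\label{e:isol}
\sigma_o(\psi-\varphi+M\log|z|)<\sigma.
\end{equation}
Then there is $v\in\cA_n$ centred at $o$ with $v(\varphi)-v(\psi)=\sigma A(v)$.
\end{Proposition}

\begin{proof}
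Choose an integer $L\geq1$ with
$\sigma_o(\psi-\varphi+M\log|z|)+\frac ML\sigma_o(-\varphi)<\sigma$. Put
$\tilde\varphi=\max(\varphi,L\log|z|)$ and $\tilde\psi=\max(\psi,L\log|z|)$.
Then $\tilde\psi-\tilde\varphi\le\max(0,\psi-\varphi)$. Distinguishing whether
$\varphi\ge L\log|z|$ or not, we also get
$$\psi-\varphi\le\max\bigl(\tilde\psi-\tilde\varphi,\
\psi-\varphi+M\log|z|-\tfrac ML\varphi\bigr).$$
Hence $\sigma_o(\tilde\psi-\tilde\varphi)=\sigma$.

The ideals $\cI(2m\tilde\varphi)_o$ and $\cI(2m\tilde\psi)_o$ contain all
monomials of degree $Lm$. For each, choose polynomial generators of degree at most
$Lm$ that include these monomials. Let $\mathfrak a_m,\mathfrak b_m\subset\C[z]$
be the ideals they generate. As usual, the value of an ideal is the least value
of its generators. Put $\sigma_m=\sigma_o(\tilde\psi_m-\tilde\varphi_m)$, and take
$m\ge2/\sigma$. By \eqref{e:close}, $\sigma_m\to\sigma$ and $\sigma_m\ge\sigma/2$.
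By \eqref{e:res}, applied to an algebraic log resolution, there is a divisorial
valuation $v_m$ centred at $o$ with
\begin{equation}\label{e:vm}
A(v_m)=1,\qquad v_m(\mathfrak a_m)-v_m(\mathfrak b_m)=m\sigma_m.
\end{equation}
Since $z_i^{Lm}\in\mathfrak a_m$, we have $v_m(z_i)\ge\sigma_m/L$.

We claim that $v_m$ is $C$-minimal with $C=2L/\sigma+n+1$. Let $q$ be one of the
chosen generators of $\mathfrak b_m$ with $v_m(q)=v_m(\mathfrak b_m)$. Let the
$f_j$ be the chosen generators of $\mathfrak a_m$ together with
$z_1^e,\dots,z_n^e$, where $e=Lm+\lceil nm\sigma_m\rceil\le Cm\sigma_m$. Put
$$\Theta(w)=\frac{w(q)-\min_jw(f_j)}{m\sigma_m}.$$
Then $A+\Theta$ vanishes at $v_m$. If $w$ is centred at $o$, then
$A(w)+\Theta(w)\ge0$ by \eqref{e:vineq} for $\tilde\varphi_m,\tilde\psi_m$.
Otherwise $\delta=\min w(z_i)\le0$. In that case $A(w)\ge n\delta$,
$w(q)\ge Lm\delta$ and $\min w(f_j)\le e\delta$, so again $A(w)+\Theta(w)\ge0$.
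This proves the claim.

By Theorem \ref{t:degree} and Lemma \ref{l:limit}, $v=\lim_\omega v_m$ lies in
$\cA_n$ and $A(v)\le1$. It is centred at $o$, as $v(z_i)\ge\sigma/L$. For fixed
$l$ we have $\lim_\omega v_m(\tilde\varphi_l)=v(\tilde\varphi_l)$, because
$\tilde\varphi_l$ is given by finitely many polynomials. The approximation
\eqref{e:vapprox} is uniform on $\{A\le1\}$, so
$\lim_\omega v_m(\tilde\varphi)=v(\tilde\varphi)$. The same holds for
$\tilde\psi$. By \eqref{e:vm} and \eqref{e:vapprox},
$v_m(\tilde\varphi)-v_m(\tilde\psi)\ge\sigma_m-1/m$. Therefore
$v(\tilde\varphi)-v(\tilde\psi)\ge\sigma$.

In particular $v(\tilde\psi)<v(\tilde\varphi)\le Lv(\log|z|)$, which forces
$v(\tilde\psi)=v(\psi)$. As $v(\varphi)\ge v(\tilde\varphi)$, we obtain
$v(\varphi)-v(\psi)\ge\sigma\ge\sigma A(v)$. The reverse inequality is \eqref{e:vineq}.
\end{proof}

\section{Proof of Theorem \ref{t:main}}

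We may assume $F\not\equiv0$. Let $\varphi,\Psi$ be as in Lemma \ref{l:psi}, and
put $\psi=\Psi(\cdot,F)$, $G=\psi-\varphi$ and $\sigma=\sigma_o(G)<\infty$. By
\eqref{e:dc}, $c=2/\sigma$. There is nothing to prove if $\sigma=0$, so let
$\sigma>0$. We first treat an isolated singularity, and then reduce to that case
by slicing.

\subsection{Step 1: estimate \eqref{e:main} under condition \eqref{e:isol}}

Let $v$ be given by Proposition \ref{p:val}, and use the chart of Theorem
\ref{t:ELS}. By Lemma \ref{l:value}, for almost every $b$ the functions
$\varphi^b,\psi^b$ are not identically $-\infty$ and
$$\nu(\varphi^b)-\nu(\psi^b)=\sigma A(v).$$
Apply Proposition \ref{p:dual} to the pull-backs of $h$ and $F$ under
$\pi(\cdot,b)$. It gives $c_b'>0$ such that
$$|F|_h(\pi(y',b))\ge c_b'e^{\sigma A(v)\tau}
\qquad(y'\in\Sigma_\tau,\ \tau\text{ large}).$$
For large $R$, choose $\tau$ so that the right side equals $2R$. Put
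$U_R=\{z\in U:|F|_h>R\}$. Then \eqref{e:vol} gives, for almost every $b$,
$$\liminf_{R\to+\infty}R^{2/\sigma}
\int_{\{y':\ \pi(y',b)\in U_R\}}|J(y',b)|^2d\lambda_k(y')>0.$$
Integrate in $b$ and apply Fatou's lemma. Since $\pi$ is injective outside a null
set, we obtain \eqref{e:main}.

\subsection{Step 2: the general case}

We may shrink $U$. For $a>0$, \eqref{e:close} gives
$$Z_a:=\{x:\sigma_x(G)\ge a\}=\bigcap_{m>1/a}\{x:\sigma_x(G_m)\ge a-1/m\}.$$
By \eqref{e:res} and the proper mapping theorem, $Z_a$ is a proper analytic
subset. As $a$ increases to $\sigma$, these sets decrease to $Z:=Z_\sigma$, which
contains $o$. Decreasing sequences of analytic sets are locally stationary. So we
may assume that $Z_a=Z$ in $U$ for some $a\in(0,\sigma)$.

Choose a smooth point of $Z$ in $U$ and a small coordinate polydisc around it,
with coordinates $(z',z'')\in\C^l\times\C^{n-l}$ in which $Z=\{z'=0\}$. In this
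step, a superscript $b$ denotes restriction to the slice $\{z''=b\}$. We claim
that there is $M>0$ such that for almost every $b$,
\begin{equation}\label{e:slices}
\sigma_0(G^b+M\log|z'|)<\sigma\le\sigma_0(G^b).
\end{equation}

For the first inequality, fix $m$ with $a+2/m<\sigma$. By \eqref{e:close} and
\eqref{e:res}, every $D_i$ with $\kappa_i>a+1/m$ maps into $Z_a=Z$, so
$z'\circ\mu$ vanishes along it. For large $M$ it follows that
$\sigma_x(G_m+M\log|z'|)\le a+1/m$ throughout the polydisc. Hence
$\sigma_x(G+M\log|z'|)\le a+2/m$ there, and Fubini's theorem gives the inequality.

For the second, let $m>1/\sigma$ be arbitrary. By Fubini's theorem, \eqref{e:dem}
for $\varphi$ and $\psi$ restricts to almost every slice. Thus
$\sigma_0(G^b)\ge\sigma_0(G_m^b)-1/m$. By Sard's theorem, almost every $b$ is a
regular value of $z''\circ\mu$ on $Y$ and on all intersections of the $D_i$.
Since $(0,b)\in Z$, some $D_i$ with $\kappa_i\ge\sigma-1/m$ meets $\mu^{-1}(0,b)$.
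The fibre $Y_b=\{z''\circ\mu=b\}$ is smooth, and $\sum D_j$ restricts to a simple
normal crossing divisor on it. The Jacobian of $\mu|_{Y_b}$ is, up to a unit, the
restriction of that of $\mu$. The change of variables behind \eqref{e:res}
therefore gives $\sigma_0(G_m^b)\ge\kappa_i$. So $\sigma_0(G^b)\ge\sigma-2/m$, and
letting $m\to\infty$ proves \eqref{e:slices}.

By \eqref{e:slices}, Step 1 applies to almost every slice, and the critical
exponent $2/\sigma_0(G^b)$ on the slice is at most $c$. Hence
$$\liminf_{R\to+\infty}R^c\lambda_l(\{z':|F|_h(z',b)>R\})>0$$
for almost every $b$. Fatou's lemma gives \eqref{e:main}.

Finally, if $|F|_h^c$ were integrable on a neighborhood $U$ of $o$, then
$R^c\lambda_n(U_R)\le\int_{U_R}|F|_h^c\,d\lambda_n\to0$, contradicting
\eqref{e:main}. So integrability of $|F|_h^p$ implies $p<c$, and any $q\in(p,c)$
has the required property. \qed

\section{Proof of Theorem \ref{t:sheaf}}

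The statements are local, so we work on a small ball $U$ over which $E$ is trivial.

\subsection{Step 1: strong openness}

The first equality in (1) follows from Theorem \ref{t:main}. It can be written as
\begin{equation}\label{e:open}
\cE^p(h)_x=\{s:\ \sigma_x(\log|s|_h)<2/p\}.
\end{equation}
The second equality follows from the subadditivity of $\sigma_x$, since
$\sigma_x(-\chi)<\infty$ and $\chi$ is locally bounded above.

For (2), let $\varphi^{(j)}$ be the function of Lemma \ref{l:psi} attached to
$h_j$. These functions increase to $\varphi$ almost everywhere. We have
$$|s|_{h_j}\le C_r|s|_h\,e^{\varphi-\varphi^{(j)}}.$$
Indeed, for Hermitian metrics the eigenvalues of $h_j$ relative to $h$ are at
least $1$, so each is at most their product. The general case follows from John's
theorem.

We now use the known scalar case of (2): if psh functions $u_j$ increase almost
everywhere to a psh function $u$, then $\cI(u)=\bigcup\cI(u_j)$
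\cite{GZ,Hiep,Lem}. Given $m$, it shows that
$\cI(2m\varphi)_x=\cI(2m\varphi^{(j)})_x$ for large $j$. For such $j$,
\eqref{e:dem} gives
$$\sigma_x(\varphi-\varphi^{(j)})\le\sigma_x(\varphi_m-\varphi^{(j)})\le1/m.$$
By \eqref{e:open}, $\cE^p(h)\subset\bigcup\cE^p(h_j)$. The other inclusion is obvious.

\subsection{Step 2: coherent sheaves attached to a divisor}

Let $Y$ be a complex manifold with a Griffiths semi-positive metric on
$Y\times\C^r$. Let $D\subset Y$ be a connected smooth closed hypersurface, with
local equation $y_1$. For a germ $s$ at a point of $D$, let $\nu_D(s)$ be the
generic Lelong number of $\Psi(\cdot,s)$ along $D$, with $\nu_D(0)=\infty$. By
\eqref{e:dc}, $\nu_D(s+s')\ge\min(\nu_D(s),\nu_D(s'))$.

\begin{Lemma}\label{l:div}
For each $\theta\in\R$ there is a coherent subsheaf $\mathcal S\subset\cO_Y^r$,
equal to $\cO_Y^r$ outside $D$, such that for all $y\in D$,
$$\{s:\nu_D(s)>\theta\}\subset\mathcal S_y\subset\{s:\nu_D(s)\ge\theta\}.$$
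\end{Lemma}

\begin{proof}
Let $\delta$ be the generic Lelong number of $\varphi$ along $D$. Let $\mathcal N$
be the sheaf of sections $s$ for which
\begin{equation}\label{e:density}
|s|_h^2e^{-2\varphi}|y_1|^{4\delta-2\theta-2}
\end{equation}
is locally integrable. Locally, for a large integer $l$, it is the inverse image
under multiplication by $y_1^l$ of the sheaf in Lemma \ref{l:twist} with
$\chi=(l-2\delta+\theta+1)\log|y_1|$. So $\mathcal N$ is coherent.

Let $s\not\equiv0$. By Siu's theorem we can write
$\Psi(\cdot,s)=\nu_D(s)\log|y_1|+\psi'$ and $\varphi=\delta\log|y_1|+\varphi'$,
where $\psi',\varphi'$ are psh with zero Lelong numbers at almost every point of
$D$. At such a point $y$, every real power of $e^{\psi'}$ and of $e^{\varphi'}$
is integrable near $y$. The function \eqref{e:density} is comparable to
$|y_1|^{2(\nu_D(s)-\theta)-2}e^{2\psi'-4\varphi'}$. By H\"older's inequality,
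$s\in\mathcal N_y$ if $\nu_D(s)>\theta$, and $s\notin\mathcal N_y$ if
$\nu_D(s)<\theta$.

Put $\mathcal M=\mathcal N+y_1^N\cO_Y^r$, with an integer $N>\max(\theta,0)$.
Every local section of $\mathcal M$ satisfies $\nu_D\ge\theta$. Let
$\mathcal S\subset\cO_Y^r$ be the double dual of $\mathcal M$. It is coherent, and
it consists of the sections that lie in $\mathcal M$ outside an analytic set of
codimension at least two. This gives the second inclusion. If $\nu_D(s)>\theta$,
the set where $s\notin\mathcal M$ is an analytic subset of $D$ of measure zero in
$D$. This gives the first inclusion.
\end{proof}

\subsection{Step 3: coherence of $\cE^p(h)$}

Let $a>0$ and $m\ge1$. Take a log resolution $\mu:Y\to U$ of $\cI(2m\varphi)$,
with divisor $\sum D_i$, and put
$$\theta_i=\ord_{D_i}\varphi_m-aA(D_i).$$
Let $\mathcal S_i$ be the sheaf given by Lemma \ref{l:div} for $\mu^*h$, $D_i$ and
$\theta_i$. By Grauert's theorem,
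$\mathcal F_{a,m}:=\mu_*(\bigcap_i\mathcal S_i)$ is a coherent subsheaf of
$\mu_*\cO_Y^r=\cO_U^r$. We claim that for every $x\in U$,
\begin{equation}\label{e:sandwich}
\{s:\sigma_x(\log|s|_h)<a\}\subset(\mathcal F_{a,m})_x
\subset\{s:\sigma_x(\log|s|_h)\le a+1/m\}.
\end{equation}

Let $s\ne0$ belong to the set on the left. By \eqref{e:dc} and \eqref{e:dem},
$e^{2(\Psi(\cdot,s)-\varphi_m)/a'}$ is integrable near $x$ for some $a'\in(0,a)$.
Pull back to $Y$, and apply the argument with H\"older's inequality from Lemma
\ref{l:div} at almost every point of $D_i$ near $\mu^{-1}(x)$. It gives
$$\nu_{D_i}(\mu^*s)\ge\ord_{D_i}\varphi_m-a'A(D_i)>\theta_i.$$
So $s\in(\mathcal F_{a,m})_x$.

Next let $s\in(\mathcal F_{a,m})_x$, and let $y_i$ be local equations of the $D_i$
at a point of $\mu^{-1}(x)$. Siu's theorem gives
$\Psi(\cdot,s)\circ\mu\le\sum\theta_i\log|y_i|+O(1)$, that is,
$$(\Psi(\cdot,s)-\varphi_m)\circ\mu\le-a\sum_iA(D_i)\log|y_i|+O(1).$$
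Hence $\sigma_x(\Psi(\cdot,s)-\varphi_m)\le a$. Since
$\sigma_x(\varphi_m-\varphi)\le1/m$, this proves \eqref{e:sandwich}.

By \eqref{e:open} and \eqref{e:sandwich},
$$\cE^p(h)|_U=\sum\mathcal F_{a,m},$$
where the sum runs over rational $a>0$ and integers $m\ge1$ with $a+1/m<2/p$. By
the strong Noetherian property of coherent sheaves, the partial sums are locally
stationary. Therefore $\cE^p(h)$ is coherent. \qed

\end{document}
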